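# Rate Balancing and the Convergence Rate of CART in Additive Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how fast the regression trees of CART converge when the regression function is a sum of $s$ univariate functions of bounded variation. Klusowski and Tian proved the rate $1/\log n$ for this model. The known polynomial rates require additional assumptions on the gain of a split, which additive functions need not satisfy. We show that no such assumption is needed when the covariates are independent, or when the relevant ones have a Lipschitz log-density and are independent of the rest. CART then converges at the rate $n^{-1/(s+1)}$ up to logarithmic factors, and this exponent is exact for stopping by a minimum impurity decrease. The proof shows that greedy splitting balances the resolution given to the different covariates. Under the sufficient impurity decrease condition it gives the rate $n^{-2/(s+2)}$, whatever the constant in that condition. Finally, if the density of the covariates is only known to lie between $1/2$ and $3/2$, no stopping or pruning rule improves on $1/\log n$ in the worst case, even in dimension eight.

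## I. Introduction

The CART algorithm [1] fits a regression function by repeatedly cutting a cell of the covariate space in two, each time choosing the axis-parallel cut that most reduces the training error. It is among the most widely used methods of statistical learning, and it underlies random forests. Its cells depend on the responses in a complicated way, and its accuracy is therefore poorly understood. The standard test case has been the additive model, for which Scornet, Biau and Vert [2] proved consistency. Klusowski and Tian [3] then obtained a mean squared error of order $1/\log n$ from $n$ samples, for all additive functions of bounded variation and all covariate distributions. In the other direction, Tan, Agarwal and Yu [4] showed that honest trees, whose leaf values come from fresh data, cannot beat $n^{-2/(s+2)}$ when there are $s$ relevant covariates. To our knowledge it has remained open, for fixed $s$, whether the rate of CART in this model is logarithmic or polynomial. This paper answers that question.

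Polynomial rates have so far been obtained by assuming that splits are productive. The *sufficient impurity decrease* (SID) condition of Chi, Vossler, Fan and Lv [5] asks that in every cell some split remove a fraction $\lambda$ of the variance. Under SID, Mazumder and Wang [6] proved the rate $n^{-\varphi(\lambda)}$ up to logarithms, where
$$\varphi(\lambda)=\frac{-\log_2(1-\lambda)}{1-\log_2(1-\lambda)} .$$
This exponent vanishes as $\lambda\to0$, and oscillating additive functions have arbitrarily small $\lambda$. Related assumptions on the gain appear in [7], [8]. Other results concern binary covariates [9], [10], a modified splitting criterion [11], or trees that are optimized globally [12].

We find that the answer depends on the law of the covariates. If they are independent, or dependent in a smooth way, the error of CART is at most of order $n^{-1/(s+1)}$ up to logarithms, for every additive function of bounded variation. The exponent is exact for the rule that stops when the impurity decrease falls below a threshold set above the noise level. If SID also holds, the rate becomes $n^{-2/(s+2)}$, so that $\lambda$ moves from the exponent into the constant. If the density is merely bounded above and below, the rate $1/\log n$ of [3] is optimal, however the tree is stopped or pruned.

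Our method is taken from the work of Tarighati and Jaldén [13] on rate allocation in sensor networks. They had to compare quantizers whose cells cannot be computed. They did so by proving an inequality for a one bit quantizer conditioned on an arbitrary interval, and summing it over the unknown cells with the Cauchy–Schwarz inequality. They concluded that bits should be shared evenly among the sensors. We apply this scheme with a covariate in the role of a sensor and a split in the role of a bit, although the one bit inequality that we need is a different one. The conclusion is again a form of rate balancing: CART does not resolve any covariate finely while another still offers a substantial gain. We also use a lower bound on the gain from [3], and the companding description of quantizers that goes back to Bennett [14].

Section II sets up the problem and recalls the result of [3]. Section III proves the balancing property and the upper bounds. Section IV gives the examples that yield the lower bounds. Section V discusses the scope of the results, and Section VI concludes.

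## II. Problem Statement

We observe $n\ge2$ independent copies of $(X,Y)$, where $X\in(0,1]^p$ and
$$Y=f(X)+W,\qquad 0\le f\le 1,\qquad \mathbb E[e^{uW}\mid X]\le e^{u^2/2}\ \text{ for all } u\in\mathbb R .$$
A *cell* is a product $A=I_1\times\cdots\times I_p$ of intervals of the form $(a,b]$, called its sides. For a set $S$ of coordinates, $A$ is an *$S$-cell* if $I_j=(0,1]$ for all $j\notin S$. We write $w(A)=\Pr(X\in A)$, and we let $m(A)$ and $\sigma^2(A)$ be the mean and variance of $f(X)$ given $X\in A$.

A *split* along coordinate $j$ at $t$ divides $A$ into $A'=A\cap\{x_j\le t\}$ and $A''=A\setminus A'$. Its *gain* is
$$\Delta=\frac{w(A')w(A'')}{w(A)}\big(m(A')-m(A'')\big)^2, \tag{1}$$
which is zero if either part has zero probability. With $\tau=w(A')/w(A)$, the *conditional gain* $\delta=\Delta/w(A)$ can also be written as
$$\delta=\frac{\tau}{1-\tau}\big(m(A')-m(A)\big)^2=\frac{\operatorname{Cov}\big(f(X),\mathbf 1\{X_j\le t\}\mid X\in A\big)^2}{\tau(1-\tau)} . \tag{2}$$
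We denote the suprema over all splits of $A$ by $\Delta^\star(A)$ and $\delta^\star(A)$. The empirical gain $\hat\Delta$ is obtained from (1) by using the sample frequencies $\hat w$ and the sample means $\hat m$ of $Y$. It equals the decrease in mean squared training error caused by the split.

CART starts from $(0,1]^p$. In every cell with at least two distinct sample points, it applies a split that maximizes $\hat\Delta$ among those leaving sample points on both sides. Ties may be broken in any way. The resulting tree $T_{\max}$ has at most $n$ leaves. A *subtree* is obtained by turning some internal nodes into leaves, and $|T|$ is the number of leaves of $T$. We consider the two classical ways of selecting a subtree [1].

- The *stopped* tree $T_\eta$ follows $T_{\max}$ from the root for as long as the splits have $\hat\Delta>\eta$.
- The *pruned* tree $T^{\rm pr}_\eta$ minimizes the training error plus $\eta|T|$ over all subtrees of $T_{\max}$.

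On each leaf $A$ of $T$, the estimate $\hat f_T$ equals $\bar m(A)$, the value of $\hat m(A)$ clipped to $[0,1]$. The risk and the squared bias of $T$ are
$$\mathcal R(T)=\int(\hat f_T-f)^2\,dP_X,\qquad b(T)=\sum_{A\text{ leaf of }T}w(A)\sigma^2(A).$$
A split lowers $b$ by exactly its gain. Every function that is constant on the leaves of $T$ has risk at least $b(T)$.

We call $f$ *additive* if $f(x)=\sum_{j\in S}f_j(x_j)$, where $|S|=s\ge 1$ and each $f_j$ is right-continuous with total variation at most $V$. We take $V\ge1$ throughout. The following known result is our point of comparison, and it is not used in the proofs.

**Theorem 1 (Klusowski and Tian [3]).** If $f$ is additive, then for any law of $X$ the CART tree of depth $D$ has expected risk
$$O\!\left(\frac{s^2V^2}{D}+\frac{2^D\log^2 n\,\log(np)}{n}\right).$$

The best choice of $D$ gives the order $1/\log n$. The proof in [3] rests on a lower bound for the gain, and we will need its population version with the variation restricted to the cell.

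**Lemma 1 (after [3]).** Let $f$ be additive, let $\mu_j=|df_j|$ be the variation measure of $f_j$, and let $X_j$ have no atoms for $j\in S$. Then every cell $A$ with $w(A)>0$ satisfies
$$w(A)\sigma^2(A)\le\frac12\sqrt{w(A)\Delta^\star(A)}\;\sum_{j\in S}\mu_j(I_j). \tag{3}$$

*Proof:* On $I_j$, the function $f_j(x)$ equals a constant plus $\int_{I_j}\mathbf 1\{x\ge t\}\,df_j(t)$. Hence
$$\sigma^2(A)=\sum_{j\in S}\int_{I_j}\operatorname{Cov}\big(f(X),\mathbf 1\{X_j\ge t\}\mid X\in A\big)\,df_j(t).$$
By (2), each covariance is at most $\frac12\sqrt{\delta^\star(A)}$ in absolute value. ∎

Used one level at a time, (3) shows that depth $O(1/\varepsilon)$ reduces the bias to $\varepsilon$. A tree of that depth may have exponentially many leaves, and this is where the logarithm in Theorem 1 comes from. We will count the leaves directly. The next lemma, which is of a standard kind, allows us to do so with population gains. Put
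$$\eta_n(k)=C_0\,\frac{k\log n+\log p}{n},$$
where $C_0$ is a sufficiently large absolute constant.

**Lemma 2.** Let $X$ have any law, let $S$ be nonempty, and let $\eta\ge\eta_n(|S|)$. With probability at least $1-1/n$ the following event $\mathcal E_S$ occurs. Every split of every $S$-cell, along any coordinate, satisfies
$$\big|\sqrt{\hat\Delta}-\sqrt\Delta\big|\le\sqrt\eta/4, \tag{4}$$
and every $S$-cell $A$ containing a sample point satisfies
$$w(A)\big(\bar m(A)-m(A)\big)^2\le\eta. \tag{5}$$

*Proof:* See Appendix A.

Suppose that $\mathcal E_S$ occurs and that $T_\eta$ splits an $S$-cell $A$. The chosen split has $\hat\Delta>\eta$ and maximizes $\hat\Delta$, so (4) gives $\sqrt\Delta\ge\frac34\sqrt{\hat\Delta}$ and $\sqrt{\Delta^\star(A)}\le\frac54\sqrt{\hat\Delta}$. This split therefore satisfies
$$\Delta\ge\eta/2\qquad\text{and}\qquad\delta\ge\delta^\star(A)/4. \tag{6}$$
If instead the $S$-cell $A$ is a leaf of $T_\eta$, all of its splits have $\hat\Delta\le\eta$, and (4) gives
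$$\Delta^\star(A)\le2\eta. \tag{7}$$

## III. Main Results

We first state a sufficient condition for rate balancing. It does not involve gains, and it does not require additivity.

**Definition.** The model is *regular* with parameters $(s,V,\Lambda)$ if there is a set $S$ of $s$ coordinates with the following properties.

- (R1) The function $f$ depends only on $x_S$, and each $X_j$ with $j\notin S$ is independent of $X_S$.
- (R2) The vector $X_S$ has a positive density $\pi$ on $(0,1]^s$, and $|\log\pi(x)-\log\pi(x')|\le\Lambda\|x-x'\|_1$.
- (R3) For each $j\in S$ there is a measure $\mu_j$ on $(0,1]$ of mass at most $V$ such that $|f(x)-f(x')|\le\mu_j((x_j,x_j'])$ whenever $x$ and $x'$ differ only in coordinate $j$ and $x_j<x'_j$.

Additive functions satisfy (R3) with $\mu_j=|df_j|$. Lipschitz functions satisfy it with a multiple of Lebesgue measure. CART is unaffected by increasing transformations of the coordinates, so the case $\Lambda=0$ covers independent covariates with arbitrary continuous marginals.

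In this section the model is regular, and $\hat T$ denotes either of the following trees:
$$\hat T=T_\eta\ \text{ with }\ \eta_n(s)\le\eta\le1,\qquad\text{or}\qquad \hat T=T_\eta^{\rm pr}\ \text{ with }\ \eta_n(p)\le\eta\le1. \tag{8}$$
We let $\mathcal E$ be $\mathcal E_S$ in the first case and $\mathcal E_{\{1,\dots,p\}}$ in the second. By (R1), a split of an $S$-cell along $j\notin S$ has zero gain. Induction from the root and (6) show that, on $\mathcal E$, every node of $T_\eta$ is an $S$-cell.

**Lemma 3.** On $\mathcal E$, every subtree $T$ of $T_\eta$ satisfies
$$\mathcal R(\hat T)\le4\,b(T)+\eta|T|. \tag{9}$$

*Proof:* The tree $\hat T$ contains $T_\eta$. Indeed, if a leaf of $T^{\rm pr}_\eta$ were an internal node of $T_\eta$, splitting it would lower the penalized error.

Let $k=|\hat T|-|T|$. The $k$ splits that lead from $T$ to $\hat T$ have total empirical gain at least $k\eta$. This follows from the stopping rule in the first case of (8), and from optimality in the second. By (4), each of them has $\hat\Delta\le2\Delta+\eta/8$. Their population gains add up to at most $b(T)$. Thus $\frac78k\eta\le2b(T)$, and $k\eta\le3b(T)$. Finally, (5) gives
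$$\mathcal R(\hat T)\le b(\hat T)+\eta|\hat T|\le b(T)+\eta|T|+k\eta .\qquad∎$$

It remains to find a small subtree with small bias. The obstacle is that CART may cut thin slices off the ends of a cell. The next lemma is our one bit inequality. It says that a nearly optimal split creates a slice only where the model varies on the scale of that slice. Put
$$\tilde\mu_j=\mu_j+2\Lambda\cdot\text{Leb},$$
where Leb is Lebesgue measure on $(0,1]$.

**Lemma 4.** Let $A$ be any $S$-cell, and consider a split of $A$ along $j\in S$ with $\delta>0$ and $\delta\ge\delta^\star(A)/4$. Let $J$ be either of the two intervals into which it divides $I_j$. Then there is an interval $J'$ with $J\subseteq J'\subseteq I_j$ such that
$$|J'|\le16e^\Lambda|J|\qquad\text{and}\qquad\tilde\mu_j(J')\ge\sqrt\delta. \tag{10}$$

*Proof:* For $t\in I_j$, let $g(t)=\mathbb E[f(X)\mid X\in A,\ X_j=t]$, computed from the density $\pi$. Take $t<t'$ in $I_j$. By (R2), the conditional densities of the other coordinates in $S$ at $t$ and at $t'$ have ratio at least $e^{-2\Lambda(t'-t)}$. Their total variation distance is therefore at most $2\Lambda(t'-t)$. Together with (R3) and $0\le f\le1$, this gives
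$$|g(t)-g(t')|\le\tilde\mu_j((t,t']).$$
In particular, two weighted averages of $g$ over an interval $J'$ differ by at most $\tilde\mu_j(J')$.

For an interval $I\subseteq I_j$, let $\tau_I=\Pr(X_j\in I\mid X\in A)$ and $m_I=m(A\cap\{x_j\in I\})$. Then $m_I$ is a weighted average of $g$ over $I$. The density of $X_j$ given $X\in A$ varies by a factor of at most $e^\Lambda$ on $I_j$. Hence the first inequality in (10) holds whenever $\tau_{J'}\le16\tau_J$.

If $\tau_J\ge1/16$, take $J'=I_j$. By (1), $|m_J-m_{I_j\setminus J}|\ge2\sqrt\delta$, and (10) follows.

If $\tau_J<1/16$, extend $J$ from its end of $I_j$ to an interval $J'$ with $\tau_{J'}=16\tau_J$. Cutting off $J'$ is also a split of $A$. By (2),
$$\frac{16\tau_J}{1-\tau_J}\big(m_{J'}-m(A)\big)^2\le\delta^\star(A)\le4\delta=\frac{4\tau_J}{1-\tau_J}\big(m_J-m(A)\big)^2 .$$
Thus $|m_{J'}-m(A)|\le\frac12|m_J-m(A)|$, and
$$\tilde\mu_j(J')\ge|m_J-m_{J'}|\ge\tfrac12|m_J-m(A)|\ge\tfrac12\sqrt{15\,\delta}\ge\sqrt\delta.\qquad∎$$

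*Remark:* As in [13], the inequality holds for every cell, so we never need to know which cells the algorithm produces. The position of an exactly optimal split was related to its gain in [7]. For our purposes the inequality must tolerate approximate optimality, and it must involve a measure that does not depend on the cell.

We can now state the balancing property. Let
$$k_\eta=1+\big\lfloor\log_2(2e^\Lambda/\eta)\big\rfloor,\qquad B=64e^\Lambda(V+2\Lambda)\,k_\eta .$$
Then $B\le C_\Lambda V\log(2/\eta)$. Here and below, $C_\Lambda$ denotes a constant depending only on $\Lambda$.

**Theorem 2.** There are probability measures $\nu_j$ on $(0,1]$, $j\in S$, with the following property. On $\mathcal E$, for every $r\in(0,1]$, the tree $T_\eta$ has a subtree $T$ in which each leaf $A$ satisfies
$$\nu_j(I_j)\ge r\quad\text{for all }j\in S, \tag{11}$$
$$\Delta^\star(A)\le2\eta+4B^2r^2w(A). \tag{12}$$
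Consequently,
$$|T|\le r^{-s}\qquad\text{and}\qquad\sum_{A\text{ leaf of }T}\mu_j(I_j)\le Vr^{1-s}\quad\text{for all }j\in S. \tag{13}$$

*Proof:* Let $U_i$ be the uniform distribution on $[-2^{-i},2^{-i}]$. The measure
$$\frac1{k_\eta(V+2\Lambda)}\sum_{i=0}^{k_\eta-1}\tilde\mu_j*U_i$$
has mass at most one. Restrict it to $(0,1]$ and add a multiple of Leb to obtain a probability measure $\nu_j$.

Consider a split of $T_\eta$ along $j$, and let $J$ be one of the two sides that it creates. By (6), Lemma 4 applies and provides $J'$. The density of $X_j$ is at most $e^\Lambda$, and by (1) the gain is at most the probability of either part. Therefore
$$\eta/2\le\Delta\le\Pr(X_j\in J)\le e^\Lambda|J'| .$$
It follows that $2^{-i-1}<|J'|\le2^{-i}$ for some $i\in\{0,\dots,k_\eta-1\}$. For every $y\in J'$ we have $J\subseteq[y-2^{-i},y+2^{-i}]$. Using (10),
$$(\tilde\mu_j*U_i)(J)\ge\tilde\mu_j(J')\,\frac{|J|}{2^{1-i}}\ge\tilde\mu_j(J')\,\frac{|J|}{4|J'|}\ge\frac{\sqrt\delta}{64e^\Lambda}.$$
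Every split of $T_\eta$ thus satisfies
$$\nu_j(J)\ge\sqrt\delta/B. \tag{14}$$

Let $T$ follow $T_\eta$ from the root for as long as the splits have $\delta\ge B^2r^2$. Each side of a leaf of $T$ is either $(0,1]$ or was created by such a split, so (14) gives (11). If a leaf of $T$ is also a leaf of $T_\eta$, then (12) follows from (7). Otherwise its split in $T_\eta$ has $\delta<B^2r^2$, and (12) follows from (6).

The leaves partition $(0,1]^S$. Evaluating two product measures on this partition gives
$$\sum_A\prod_{i\in S}\nu_i(I_i)=1,\qquad\sum_A\mu_j(I_j)\prod_{i\in S\setminus\{j\}}\nu_i(I_i)\le V .$$
Inserting (11) yields (13). ∎

*Remark:* The distribution function of $\nu_j$ acts as a compander, and $\log_2(1/\nu_j(I_j))$ is the number of bits that a cell spends on covariate $j$. Theorem 2 says that no covariate receives more than $R$ bits before the conditional gains of *all* covariates have dropped to $4B^24^{-R}$. The subtree $T$ is only a tool of the analysis, and the algorithm does not need to know it.

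Summing Lemma 1 over the leaves of a balanced subtree gives our main result.

**Theorem 3.** Let the model be regular and let $f$ be additive. For either tree in (8), with probability at least $1-1/n$,
$$\mathcal R(\hat T)\le C_\Lambda\,sV^2\log(2/\eta)\;\eta^{1/(s+1)} .$$
In particular, the stopped tree with $\eta=\eta_n(s)\le 1$ has
$$\mathcal R(T_\eta)\le C_\Lambda\,sV^2\log n\left(\frac{s\log n+\log p}{n}\right)^{1/(s+1)} .$$

*Proof:* Apply Theorem 2 with $\mu_j=|df_j|$ and $r=\eta^{1/(s+1)}$. By (3) and (12),
$$b(T)\le\frac12\sum_{j\in S}\sum_A\Big(\sqrt{2\eta\,w(A)}+2Br\,w(A)\Big)\mu_j(I_j).$$
We have $\sum_Aw(A)=1$ and $\mu_j(I_j)\le V$. The Cauchy–Schwarz inequality and (13) give
$$\sum_A\sqrt{w(A)}\,\mu_j(I_j)\le\Big(\sum_A\mu_j(I_j)^2\Big)^{1/2}\le Vr^{(1-s)/2}.$$
Since $\eta r^{1-s}=r^2$, it follows that $b(T)\le sV(1+B)r$. Also $\eta|T|\le\eta r^{-s}=r$. Lemma 3 completes the proof. ∎

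The same subtree improves the known rates under SID. Here $f$ need not be additive.

**Theorem 4.** Let the model be regular, and suppose that $\delta^\star(A)\ge\lambda\sigma^2(A)$ for every $S$-cell $A$, where $0<\lambda\le1$. For either tree in (8), with probability at least $1-1/n$,
$$\mathcal R(\hat T)\le\frac{C_\Lambda V^2}{\lambda}\log^2(2/\eta)\;\eta^{2/(s+2)} .$$

*Proof:* Apply Theorem 2 with $r=\eta^{1/(s+2)}$, so that $\eta|T|\le r^2$. By (12),
$$b(T)\le\frac1\lambda\sum_A\Delta^\star(A)\le\frac{(2+4B^2)\,r^2}{\lambda}.$$
The claim follows from Lemma 3. ∎

*Remark:* If $f$ is $V$-Lipschitz in each coordinate, then (10) directly gives (14) with $\nu_j=\text{Leb}$ and $B=16e^\Lambda(V+2\Lambda)$. The factors $\log(2/\eta)$ in Theorems 3 and 4 can then be dropped.

## IV. Examples

We now show that neither the exponent in Theorem 3 nor the need for an assumption such as (R2) comes from the proof. It is well known that interactions can be hidden from greedy splitting, see for example [10]. In our examples an *additive* component is hidden. A rapid oscillation of amplitude $a$ and bounded variation has variance of order $a^2$, but it may offer a conditional gain of only order $a^4$. CART then spends its samples on other covariates. The results below hold for every noise $W$ allowed in Section II, and $c$ denotes a positive absolute constant.

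### A. Independent Covariates

**Theorem 5.** Let $p=s$ and let $X$ be uniform on $(0,1]^s$.

(a) For every $s\ge1$ and every $\eta\in[\eta_n(s),1]$, there is an additive $f$ with $1$-Lipschitz components such that, with probability at least $1-1/n$,
$$\mathcal R(T_\eta)\ge\frac{\eta^{1/(s+1)}}{1280\,s}.$$

(b) For every $s\ge6$ and all sufficiently large $n$, there is an additive $f$ with $V=1$ such that, with probability at least $1-1/n$, every subtree $T$ of $T_{\max}$ has
$$b(T)\ge\frac cs\,n^{-1/(s-3)}.$$

*Proof:* Part (b) is proved in Appendix B. For part (a), put $r=\eta^{1/(s+1)}$. Let $K$ be the least positive integer for which $a=1/(4\pi K)$ satisfies $a^2\le r/(80s)$. Then $a^2\ge r/(320s)$. Define
$$\phi(t)=a\sin\!\Big(\frac{t-1/4}{a}\Big)\mathbf 1\big\{\tfrac14\le t\le\tfrac34\big\},\qquad f(x)=\frac14+\frac1{2s}\sum_{j<s}x_j+\phi(x_s).$$
The primitive $\int_0^t\phi$ lies in $[0,2a^2]$ and vanishes outside $[\frac14,\frac34]$. By (2), in a cell with $I_s=(0,1]$ every split along coordinate $s$ has
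$$\sqrt\delta\le\frac{2a^2}{\sqrt{3/16}}\le5a^2\le\frac r{16s}.$$
On the other hand, bisecting a side $I_j$ along which $f$ is linear with slope $1/(2s)$ shows that
$$\delta^\star(A)\ge\frac{|I_j|^2}{64s^2}. \tag{15}$$

Assume that $\mathcal E_{\{1,\dots,s\}}$ occurs and that $T_\eta$ has a split along coordinate $s$. Take such a split closest to the root. By (6) and (15), its cell has $|I_j|\le16s\sqrt\delta\le r$ for all $j<s$. Its gain is then at most $r^{s-1}\cdot r^2/256=\eta/256$, which contradicts (6).

Hence $\hat f_{T_\eta}$ does not depend on $x_s$. Its risk is at least $\operatorname{Var}\phi(X_s)=a^2/4\ge r/(1280s)$. ∎

Together with the remark after Theorem 4, part (a) shows that for fixed $s$ the worst-case risk of $T_\eta$ over Lipschitz additive functions is exactly of order $\eta^{1/(s+1)}$.

### B. Dependent Covariates

In the examples above, the covariates that distract CART are exhausted after polynomially many splits. If the density is rough, a covariate on which $f$ does not even depend can offer a small gain at every scale.

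**Theorem 6.** Let $p=8$. For all sufficiently large $n$, there are an additive $f$ with $s=7$ and $V=1$, and a density for $X$ with values in $[\frac12,\frac32]$, such that with probability at least $1-1/n$ every subtree $T$ of $T_{\max}$ has
$$b(T)\ge\frac c{\log n}.$$

*Proof:* See Appendix C.

The rate in Theorem 1 is therefore optimal under the assumptions of that theorem, already in a fixed dimension.

## V. Discussion

The table collects the worst-case rates for fixed $s$. Logarithmic factors are omitted from the polynomial rates.

| Setting | Earlier upper bound | New upper bound | New lower bound |
|---|---|---|---|
| Additive, regular | $1/\log n$ [3] | $n^{-1/(s+1)}$ | $n^{-1/(s+1)}$ for the stopped tree; $n^{-1/(s-3)}$ for every subtree if $s\ge6$ |
| SID, regular | $n^{-\varphi(\lambda)}$ [6] | $n^{-2/(s+2)}$ | |
| Additive, bounded density | $1/\log n$ [3] | | $1/\log n$ for every subtree, with $p=8$ |

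In the second row, the new exponent agrees with the lower bound of [4] for honest trees. The bound of [6] does not require regularity. However, even for a linear function with equal slopes and uniform covariates one has $\lambda\le3/(4s)$, so that $\varphi(\lambda)$ is at most about $1.1/s$ for large $s$.

The other two rows measure the cost of greediness. For an additive $f$, each relevant axis can be cut into $M$ intervals in whose interiors $f_j$ varies by at most $V/M$. The resulting grid is a tree with $M^s$ leaves and squared bias at most $(sV/M)^2$, and it attains $n^{-2/(s+2)}$ up to logarithms. By Theorem 5(b), CART is polynomially slower than this for $s\ge9$, even if an oracle prunes the tree and chooses the leaf values.

The stopped tree does not need to know $S$, $V$ or $\Lambda$. The single threshold $\eta=C_0(\log^2n+\log p)/n$ serves for all $s\le\log n$, so $p$ may be much larger than $n$. Since the risk never exceeds one, the upper bounds also hold in expectation after adding $1/n$.

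The results have some limits. Our bound for the pruned tree needs $\eta\ge\eta_n(p)$, and it is useful only when $p$ is small compared with $n$. As is usual for worst-case bounds, the examples of Section IV depend on $n$ or $\eta$. The exponent $1/(s+1)$ is shown to be exact for stopping thresholds $\eta\ge\eta_n(s)$. For the best conceivable pruning rule, we only locate it between $1/(s+1)$ and $1/(s-3)$, when $s\ge6$.

## VI. Conclusion

We asked whether CART converges at a logarithmic or a polynomial rate in additive models. A one bit inequality that holds in every cell shows that greedy splitting balances its resolution across the covariates when their law is regular. This gives the rate $n^{-1/(s+1)}$ with no assumption on the gains, and the rate $n^{-2/(s+2)}$ under sufficient impurity decrease. The first exponent is exact for the stopped tree. When the density is only bounded above and below, balancing can fail, and the logarithmic rate of Klusowski and Tian cannot be improved.

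## Appendix A: Proof of Lemma 2

We use the relative deviation inequalities of Vapnik and Chervonenkis [15, Theorem 5.1]. Suppose that a class of sets picks out at most $N$ subsets from any $2n$ points. Then, with probability at least $1-2\beta$, every set $F$ in the class satisfies
$$|P_n(F)-P(F)|\le2\sqrt{\max\{P(F),P_n(F)\}\,\frac{\log(4N/\beta)}n},$$
where $P_n$ is the empirical measure.

Let $s=|S|$, and let $\mathcal A$ consist of all $(S\cup\{j\})$-cells for $j=1,\dots,p$. Apply the inequality with $\beta=1/(4n)$ to the sets $A\cap\{f>u\}$, where $A\in\mathcal A$ and $u\in\mathbb R$. For this class $N\le p(2n+1)^{2s+3}$. Put $\zeta=C(s\log n+\log p)/n$ with a large absolute constant $C$.

Let $\tilde m(A)$ be the sample mean of $f(X)$ in $A$, let $w_+=\max\{w,\hat w\}$, and set undefined means to zero. Taking $u<0$, and then integrating over $u\in[0,1]$, we obtain for all $A\in\mathcal A$
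$$|\hat w-w|\le\sqrt{\zeta w_+},\qquad|\hat w\tilde m-wm|\le\sqrt{\zeta w_+}.$$
Since $m,\tilde m\in[0,1]$, we have $w_+|\tilde m-m|\le|\hat w-w|+|\hat w\tilde m-wm|$. Therefore
$$\big|\sqrt{\hat w}-\sqrt w\big|\le\sqrt\zeta,\qquad\sqrt{w}\,|\tilde m-m|\le2\sqrt\zeta. \tag{16}$$

Next, condition on the covariates. The cells in $\mathcal A$ pick out at most $p(n+1)^{2s+2}$ subsets of the sample. For each of them, the assumption on $W$ gives $\Pr\big(\hat w(\hat m-\tilde m)^2>\zeta\big)\le2e^{-n\zeta/2}$. So with probability at least $1-1/(2n)$, for all $A\in\mathcal A$,
$$\sqrt{\hat w}\,|\hat m-\tilde m|\le\sqrt\zeta. \tag{17}$$

Let $H(x,y)=xy/\sqrt{x^2+y^2}$ for $x,y\ge0$, with $H(0,0)=0$. This function is $1$-Lipschitz in each argument, and $H(x,y)\le\min\{x,y\}$. For a split of an $S$-cell, both parts belong to $\mathcal A$, and
$$\sqrt\Delta=H\big(\sqrt{w(A')},\sqrt{w(A'')}\big)\,|m(A')-m(A'')|.$$
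In this expression replace $m$ by $\tilde m$, then $w$ by $\hat w$, and then $\tilde m$ by $\hat m$. By (16) and (17), the three steps change it by at most $4\sqrt\zeta$, $2\sqrt\zeta$ and $2\sqrt\zeta$. Thus $|\sqrt{\hat\Delta}-\sqrt\Delta|\le8\sqrt\zeta$.

Finally, if $w(A)\le4\zeta$, then $w(\bar m-m)^2\le4\zeta$ because of the clipping. Otherwise (16) gives $\sqrt w\le2\sqrt{\hat w}$, and then (16) and (17) give $w(\bar m-m)^2\le w(\hat m-m)^2\le16\zeta$. The lemma follows with $C_0=1024\,C$. ∎

## Appendix B: Proof of Theorem 5(b)

We begin with a construction and a lemma that are also used in Appendix C.

For an integer $K\ge1$, the points $i^2/(2K^2)$ and $1-i^2/(2K^2)$, $i=0,\dots,K$, divide the unit interval into $2K$ blocks, each shorter than $1/K$. Let $\psi$ be the right-continuous function equal to $1$ on the left half of each block and $-1$ on the right half. Put
$$a=\frac1{32K},\qquad\Psi(t)=\int_0^t\psi .$$
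The total variation of $a\psi$ is less than one. We have $0\le\Psi\le1/(2K)$ and $\Psi(t)=\Psi(1-t)$. We claim that
$$\Psi(t)^2\le\frac9{4K^2}\,t(1-t). \tag{18}$$
By symmetry we may assume $t\le1/2$. On the first block, $\Psi(t)\le\min\{t,1/(4K^2)\}$, so $\Psi(t)^2\le t/(4K^2)$. On block $i\ge2$, we have $\Psi(t)\le(2i-1)/(4K^2)$ and $t\ge(i-1)^2/(2K^2)$, so $\Psi(t)^2\le9t/(8K^2)$. Since $1-t\ge1/2$, this proves (18).

**Lemma 5.** Let $X$ have a density that is at least $1/2$, and let
$$f(x)=a\sum_{j=1}^h\psi(x_j)+f_0(x_{h+1},\dots,x_p).$$
Suppose that $T_\eta$ has a family of leaves of total volume at least $1/2$, each of volume at most $v$ and with $I_1=\dots=I_h=(0,1]$. If $nvK^{-h}\le1/4$, then every subtree $T$ of $T_{\max}$ has $b(T)\ge3a^2/32$.

*Proof:* Splitting does not increase $b$, so it suffices to treat $T_{\max}$. Consider its leaves that lie inside members of the family. Those whose first $h$ sides are all shorter than $1/K$ have volume at most $vK^{-h}$ each. There are at most $n$ of them, so the others have total volume at least $1/4$.

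Let $A$ be one of the others, with $|I_j|\ge1/K$ for some $j\le h$. Since $0\le\Psi\le1/(2K)$, the average of $\psi$ over $I_j$ is at most $1/2$ in absolute value. The variance of $f$ under the uniform law on $A$ is therefore at least $3a^2/4$. The bound on the density gives $w(A)\sigma^2(A)\ge\frac38a^2\operatorname{vol}(A)$. Summing over these leaves proves the lemma. ∎

Now let $X$ be uniform, and put $d=s-5\ge1$, $\eta=\eta_n(s)$, and
$$K=\Big\lceil\big(s\,\eta^{-1/(d+2)}\big)^{1/2}\Big\rceil,\qquad f(x)=\frac14+a\sum_{j=1}^5\psi(x_j)+\frac1{2s}\sum_{j=6}^sx_j .$$
Assume that $\mathcal E_{\{1,\dots,s\}}$ occurs.

Suppose that $T_\eta$ has a split along one of the first five coordinates, and take such a split closest to the root. By (2) and (18), it has $\sqrt\delta\le3a/(2K)\le1/(16K^2)$. By (6) and (15), the last $d$ sides of its cell have length at most $16s\sqrt\delta\le s/K^2$. Its gain is then at most $(s/K^2)^{d+2}/256\le\eta/256$, which contradicts (6). So all leaves of $T_\eta$ have $I_1=\dots=I_5=(0,1]$.

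A leaf of volume $w$ has a side of length at least $w^{1/d}$ among its last $d$ sides. By (7) and (15), $w^{1+2/d}\le128s^2\eta$. Hence
$$w\le128s^2\eta^{d/(d+2)}\le128\,\eta K^4 .$$
Apply Lemma 5 with $h=5$ and $v=128\eta K^4$. Here $nvK^{-5}=128n\eta/K$ tends to zero, because $n\eta=O(\log n)$ while $K$ grows polynomially in $n$. For large $n$, every subtree thus has
$$b(T)\ge\frac{3a^2}{32}\ge\frac cs\,\eta^{1/(s-3)}\ge\frac cs\,n^{-1/(s-3)}.\qquad∎$$

## Appendix C: Proof of Theorem 6

Put
$$L=\lceil\log_2n\rceil+2,\qquad N=\big\lceil\sqrt{14L}\,\big\rceil,\qquad\varepsilon=\frac1{2N},\qquad K=100N,$$
and take $\psi$, $\Psi$ and $a$ from Appendix B. Thus $K^2$ is of order $\log n$.

Use the binary digits of $t\in(0,1]$ to drive a simple random walk that starts at zero, has steps $\pm\varepsilon$, and is stopped on reaching $\pm\frac12$. Let $g(t)$ be its position at time $L$, so that $|g|\le\frac12$. The model is
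$$f(x)=\frac12+a\sum_{j=1}^7\psi(x_j),\qquad X\text{ has density }1+\psi(x_1)\,g(x_8).$$
The coordinate $X_8$ is uniform, and $\mathbb E[f(X)\mid X_8=t]=\frac12+ag(t)$. We call $A=(0,1]^7\times I$ the *slab* over $I$, and we write $\bar g$ for the average of $g$ over $I$.

*1) Splits of a slab along the first seven coordinates.* Given $X\in A$, the variables $X_1,\dots,X_7$ are independent. The first has density $1+\bar g\psi$, and the others are uniform. Since $\psi^2=1$,
$$\operatorname{Cov}\big(\psi(X_1),\mathbf 1\{X_1\le t\}\mid X\in A\big)=\int_0^t(\psi-\bar g)(1+\bar g\psi)=(1-\bar g^2)\Psi(t).$$
For this split $\tau(1-\tau)\ge t(1-t)/4$. The same formulas hold for coordinates $2,\dots,7$ with $\bar g$ replaced by zero. By (2) and (18), every split of a slab along $j\le7$ has
$$\delta\le9a^2/K^2. \tag{19}$$

*2) Splits of a slab along the last coordinate.* Call a dyadic interval of length $2^{-k}$, $k<L$, *stopped* if on that interval the walk has stopped by time $k$. The maximal stopped intervals are disjoint, and $|g|=\frac12$ on them. Their total length is therefore at most
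$$4\int_0^1g^2\le4L\varepsilon^2\le\frac1{14}.$$
Let $E$ be the union of their concentric sevenfold dilations. Then $E$ has length at most $1/2$.

Let $I$ be an interval with $|I|\ge1/n$ and $I\not\subseteq E$. It contains a dyadic interval $Q$ with $|Q|>|I|/4\ge2^{-L}$. The sevenfold dilation of $Q$ contains $I$, so $Q$ is not stopped. Since the stopped walk is a martingale, the integrals of $g$ over the two halves of $Q$ differ by $\varepsilon|Q|$.

Put $G(t)=\int_{\inf I}^t(g-\bar g)$, and let $t_0<t_1<t_2$ be the left endpoint, midpoint and right endpoint of $Q$. Then
$$|G(t_0)-2G(t_1)+G(t_2)|=\varepsilon|Q|,$$
so $|G(t_i)|\ge\varepsilon|I|/16$ for some $i$. For the split of the slab at $x_8=t_i$, the covariance in (2) equals $aG(t_i)/|I|$. Since $\varepsilon=50/K$, we obtain
$$\delta^\star(A)\ge\frac{4a^2G(t_i)^2}{|I|^2}\ge\frac{a^2\varepsilon^2}{64}\ge\frac{39a^2}{K^2}. \tag{20}$$

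*3) The tree.* Let $\eta=\eta_n(8)$, and assume that $\mathcal E_{\{1,\dots,8\}}$ occurs. If $T_\eta$ splits the slab over $I$, then (6) gives $|I|\ge\eta/2\ge1/n$. If in addition $I\not\subseteq E$, then (6) and (20) give $\delta>9a^2/K^2$. By (19), the split is then along the last coordinate, and it produces two slabs.

By induction from the root, every point with $x_8\notin E$ lies in a leaf of $T_\eta$ that is a slab over some $I\not\subseteq E$. These leaves have total volume at least $1/2$. Each of them either has $|I|<1/n$ or satisfies $39a^2|I|/K^2\le2\eta$, by (7) and (20). In both cases $|I|\le53\,\eta K^4$.

Apply Lemma 5 with $h=7$ and $v=53\eta K^4$. Here $nvK^{-7}=53n\eta/K^3=O\big((\log n)^{-1/2}\big)$. For large $n$, every subtree of $T_{\max}$ thus has $b(T)\ge3a^2/32\ge c/\log n$. ∎
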